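\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcounter{chap}
\newcommand{\chap}[1]{\refstepcounter{chap}\par\vskip28pt
\begin{center}{\bf Chapter \thechap}\\[4pt]{\large\bf #1}\end{center}\vskip8pt}
\numberwithin{section}{chap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Mod}{\mathrm{Mod}}
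\newcommand{\ssm}{\smallsetminus}

\title{Genus two Goeritz groups are finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K30, 57K20}
\keywords{Goeritz group, Heegaard splittings, waves, bridge decompositions, virtually free groups}

\begin{document}

\begin{abstract}
Let $\Sigma$ be an irreducible genus two Heegaard surface of a closed orientable $3$-manifold. We prove that the Goeritz group of $\Sigma$ is finitely generated and virtually free. With the work of Cho and Koda on reducible splittings, this shows that every genus two Goeritz group is finitely presented. This answers a question of Minsky in genus two, and a question of Hirose, Iguchi, Kin and Koda for $3$-bridge decompositions.
\end{abstract}

\maketitle

\section*{\bf Introduction}

A Heegaard splitting $M=V\cup_\Sigma W$ determines two subgroups of the mapping class group $\Mod(\Sigma)$, consisting of the classes which extend over $V$ and of those which extend over $W$. Their intersection is the {\it Goeritz group} $\G$ of the splitting. Equivalently, $\G$ is the group of isotopy classes of orientation preserving homeomorphisms of the pair $(M,V)$. Both handlebody groups are finitely presented, but finiteness properties need not pass to an intersection. The following question is due to Y. Minsky, see \cite{Go}.

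\begin{ques}\label{q:Minsky}
Is the Goeritz group of a Heegaard splitting finitely generated?
\end{ques}

The first nontrivial case is genus two. L. Goeritz \cite{Goe} treated the genus two splitting of $S^3$ in 1933. M. Scharlemann \cite{Sc} gave a modern proof of finite generation, and E. Akbas \cite{Ak} and S. Cho \cite{Ch} found finite presentations. In a series of papers ending with \cite{CK}, Cho and Y. Koda proved that the Goeritz group of every {\it reducible} genus two splitting is finitely presented. (A splitting is reducible if some essential curve in $\Sigma$ bounds disks on both sides.)

For irreducible splittings the known results require further hypotheses. H. Namazi \cite{Na} showed that $\G$ is finite when the Hempel distance is large, and J. Johnson \cite{Jo} showed that distance four suffices. Koda and K. Takao \cite{KT} gave a diagrammatic criterion for finiteness. N. Sekino \cite{Se} computed $\G$ for genus two splittings of small Seifert manifolds with sufficiently complicated invariants. Using area bounds for sweepouts, D. Iguchi \cite{Ig} proved finite generation for a class of splittings of hyperbolic and spherical manifolds which contains the strongly irreducible ones. These results do not cover toroidal manifolds or Seifert manifolds in general, and essential tori are one of the main sources of infinite Goeritz groups, see \cite{JR}.

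We prove the following theorem, which assumes nothing about the geometry of $M$.

\begin{thm}\label{thm:main}
Let $M=V\cup_\Sigma W$ be an irreducible genus two Heegaard splitting of a closed orientable $3$-manifold. Then its Goeritz group $\G$ is finitely generated and virtually free, and $\G$ acts faithfully on $H_1(\Sigma;\Z)$. Moreover, at least one of the following holds:
\begin{enumerate}
\item $\G$ is finite or virtually infinite cyclic.
\item The splitting is induced by an open book whose page is a once-punctured torus and whose monodromy acts on the homology of the page as $\pm I$. A finite index subgroup of $\G$ maps onto $SL_2(\Z)$ with finite kernel.
\item $\G$ contains a pseudo-Anosov element, $M$ is a rational homology sphere, and $\G$ acts on a subtree of the Farey tree with finite stabilizers and finite quotient.
\end{enumerate}
\end{thm}

We do not determine which splittings fall under (3). Theorem~\ref{thm:main} and \cite{CK} together answer Question~\ref{q:Minsky} in genus two:

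\begin{cor}\label{cor:all}
The Goeritz group of every genus two Heegaard splitting of a closed orientable $3$-manifold is finitely presented.
\end{cor}

S. Hirose, D. Iguchi, E. Kin and Y. Koda defined the Goeritz group of a bridge decomposition of a link, and asked whether it is always finitely generated \cite[Question 2.10]{HIKK}. Passing to the double branched cover, we obtain:

\begin{cor}\label{cor:bridge}
The Goeritz group of every $3$-bridge decomposition of a link in $S^3$ is finitely presented.
\end{cor}

\vskip5pt
\noindent{\bf The main idea of the proof and outline of the paper:}
\vskip3pt

\noindent{\bf Main idea:} The meridian systems of a genus two handlebody form a tree, so $\G$ acts on two trees $\T_V$ and $\T_W$. The difficult case is when $\G$ contains a pseudo-Anosov element. Such an element has an axis in $\T_W$, and we follow the Heegaard diagram as the meridian system of $W$ travels along this axis. There are three steps:
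\begin{enumerate}
\item Each handle slide on the axis runs along an arc of the diagram. Otherwise it would create a wave, every later slide would do the same, and one meridian system of $V$ would remain free of waves forever. This is incompatible with pseudo-Anosov growth.
\item Consequently each pair of meridians $x,y$ on the axis is positive in two ways. There is a basis of $\pi_1(V)$ in which $x$ and $y$ are positive words, and another in which $x$ and $y^{-1}$ are positive words.
\item At the places where the axis turns, this bounds the size of the diagram in terms of $|H_1(M)|$. Hence the union of all the axes is finite modulo $\G$.
\end{enumerate}

Several of the tools have a history. The symmetry of genus two diagrams, and the use of arcs which obstruct waves, appear in Ochiai \cite{Oc}, Li--Moriah--Pinsky \cite[Section 1.3]{LMP} and Berge \cite{Be}. Our full triples are a version of Kobayashi's condition of full type \cite{Ko}. Proposition~\ref{pro:tree} is close to Berge's analysis of band sums along edges \cite[Section 3]{Be}, and Lemma~\ref{lem:dominant} is related to the uniqueness of genus two surgery sequences in \cite{CM,HH}. Reducible elements of Goeritz groups were studied by Johnson and Rubinstein \cite{JR}.

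\vskip5pt
\noindent{\bf Outline of the paper:} Chapter~\ref{cpt:prelim} concerns curves on the boundary of one handlebody and words in the free group of rank two. Chapter~\ref{cpt:axes} carries out steps (1) and (2). Chapter~\ref{cpt:proof} carries out step (3), treats the groups without pseudo-Anosov elements, and assembles the proof.

\chap{Preliminaries}\label{cpt:prelim}

The surface $\Sigma$ is closed, oriented and of genus two. We fix a hyperbolic metric on it and represent essential simple closed curves by geodesics, so that any two of them intersect minimally. A {\it multicurve} is a nonempty union of disjoint such curves. The hyperelliptic involution $\iota$ preserves every simple closed geodesic, and it exchanges the two sides of every nonseparating one \cite{HS}. Homology has integer coefficients.

\section{Meridians and trees}\label{sec:trees}

Let $V$ be a handlebody with boundary $\Sigma$.

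\begin{definition}
A {\it meridian} of $V$ is a nonseparating curve which bounds a disk in $V$. A {\it pair} is a set of two disjoint meridians and a {\it triple} is a set of three. We identify these sets with their unions. The graph $\T_V$ has the pairs and the triples as vertices, and each triple is joined to the three pairs it contains.
\end{definition}

\begin{theorem}[McCullough \cite{Mc}, Cho--McCullough \cite{CM}]\label{thm:tree}
The graph $\T_V$ is a tree.
\end{theorem}

A triple cuts $\Sigma$ into two pairs of pants, each adjacent to all three meridians, and $\iota$ exchanges them. A pair $\alpha=\{a,b\}$ cuts $\Sigma$ into a four-holed sphere $S_\alpha$. Once $a$ and $b$ are oriented, we denote the boundary circles of $S_\alpha$ by $a^\pm$ and $b^\pm$, with $+$ for the left side.

\begin{remark}\label{rem:slope}
An essential simple arc in a four-holed sphere is disjoint from exactly one isotopy class of nonperipheral essential curves. If the arc lies in $S_\alpha$ and joins $a$ to $b$, this curve is the band sum $c$ of $a$ and $b$ along the arc, and $\{a,b,c\}$ is a triple. We have $[c]=\pm([a]+[b])$ if the arc joins circles of the same sign, and $[c]=\pm([a]-[b])$ otherwise.
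\end{remark}

Let $L_V\cong\Z^2$ be the kernel of $H_1(\Sigma)\to H_1(V)$. The intersection form identifies $L_V$ with $H^1(V)$. The {\it Farey tree} of $L_V$ has vertices $\{\pm u,\pm v\}$ and $\{\pm u,\pm v,\pm(u+v)\}$, where $u,v$ is a basis, and its edges are the inclusions. Taking homology classes defines a graph map $h$ from $\T_V$ to the Farey tree. It is locally injective at each triple. A pair has infinitely many neighbors in $\T_V$, whereas its image has two.

\section{Full triples}\label{sec:full}

A multicurve $C$ is {\it disk-busting} in $V$ if it has positive geometric intersection number with the boundary of every essential disk in $V$. Throughout this section $C$ is disk-busting in $V$, and $n_a=|a\cap C|$ for a meridian $a$.

\begin{definition}\label{def:full}
A triple $p=\{a,b,c\}$ cuts $C$ into arcs. An arc joining $a$ to $b$ is an {\it $ab$-seam}, and an arc with both ends on $a$ is an {\it $a$-wave}. The triple $p$ is {\it full for $C$} if $C$ has seams of all three types. The meridian $c$ is {\it dominant} in $p$ (for $C$) if every arc has an end on $c$.
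\end{definition}

\begin{remark}\label{rem:dichotomy}
Because of $\iota$, the same types of arcs occur in the two pairs of pants. In a pair of pants, a $c$-wave crosses every $ab$-seam, $a$-wave and $b$-wave. Hence exactly one of the following holds: either $p$ is full, in which case there are no waves, or some meridian of $p$ is dominant. If $p$ is full for $C$, then it is full for every multicurve containing $C$.
\end{remark}

\begin{lemma}\label{lem:arcs}
Let $\alpha=\{a,b\}$ be a pair.
\begin{enumerate}
\item Some arc of $C$ in $S_\alpha$ joins $a$ to $b$.
\item The arcs of $C$ which join a given circle $a^\pm$ to a given circle $b^\pm$ are parallel.
\item Distinct triples which contain $\alpha$, and in which $C$ has an $ab$-seam, have distinct images under $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every simple closed curve in $S_\alpha$ bounds a disk in $V$, so $C$ meets $S_\alpha$ only in arcs. If (1) fails, consider the component of $C\cup\partial S_\alpha$ in $S_\alpha$ which contains $a^+$. One boundary curve of its regular neighborhood separates $a^+$ from $b^+$. This curve is essential in $\Sigma$ and misses $C$, a contradiction.

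Suppose that $e$ joins $a^+$ to $b^+$, the other cases being the same. Then $\iota(e)$ joins $a^-$ to $b^-$, and it cuts $S_\alpha$ into a pair of pants. Disjoint arcs from $a^+$ to $b^+$ in this pair of pants are isotopic, which proves (2). Statement (3) follows from (2) and Remark~\ref{rem:slope}, since after applying $\iota$ we may assume that the seams start on $a^+$.
\end{proof}

\begin{lemma}\label{lem:dominant}
Suppose that $c$ is dominant in $p=\{a,b,c\}$, and let $p'=\{a,c,d\}$ be another triple. Then $d$ is dominant in $p'$.
\end{lemma}

\begin{proof}
Otherwise $p'$ cuts off an arc $e$ of $C$ with both ends on $a\cup c$. This arc lies in $S_{\{a,c\}}$ and misses $d$. We show that it also misses $b$. Then $b=d$ by Remark~\ref{rem:slope}, a contradiction.

If $e$ starts on $a$, then the first curve of $p$ which it reaches is $c$, as $c$ is dominant. So $e$ ends there without meeting $b$. In the remaining case $e$ is a $c$-wave for $p'$, so it starts and ends on the same side of $c$. If $e$ crossed $b$, it would pass into the second pair of pants of $p$, and by dominance it would end on $c$ there. That is the other side of $c$.
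\end{proof}

The second assertion of the next lemma is a special case of a theorem of Zieschang \cite{Zi}.

\begin{lemma}\label{lem:minimal}
Let $\alpha=\{a,b\}$ be a pair for which $n_a+n_b$ is least. Then $\alpha$ lies in a triple which is full for $C$. Moreover, $n_a+n_b$ is the least total cyclic length of the components of $C$ over all bases of $\pi_1(V)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:arcs}(1), there is a triple $p=\{a,b,c\}$ with an $ab$-seam. If $p$ is not full, then $a$ or $b$ is dominant, say $a$. Then $n_b+n_c\le n_a<n_a+n_b$, contrary to the choice of $\alpha$. So $p$ is full.

Each arc of $C$ in $S_\alpha$ is now either a seam of $p$, or a union of two seams lying in different pairs of pants. In both cases it joins two different boundary circles. Thus $C$ spells cyclically reduced words in the basis dual to $\alpha$.

If their total length is not least, then a Whitehead automorphism shortens it \cite{Wh}. In rank two, such an automorphism replaces one of $n_a,n_b$ by $n_a+n_b-2m$, where $m$ is the number of arcs joining a given circle $a^\pm$ to a given circle $b^\pm$. So $m>0$. By Lemma~\ref{lem:arcs}(2), the band sum along these arcs meets $C$ in at most $n_a+n_b-2m$ points. This again contradicts the choice of $\alpha$.
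\end{proof}

Let $\F_V(C)$ be the subgraph of $\T_V$ formed by the triples which are full for $C$ and the pairs which they contain.

\begin{proposition}\label{pro:tree}
The graph $\F_V(C)$ is a nonempty subtree of $\T_V$, and $h$ is injective on it.
\end{proposition}

\begin{proof}
It is nonempty by Lemma~\ref{lem:minimal}. Let $p_0$ be full, let $\alpha=\{a,b\}\subset p_0$, and let $p_1=\{a,b,c\}$ be another triple containing $\alpha$.

Suppose that $C$ has an $ab$-seam in $p_1$. An $ab$-seam of $p_0$ crosses $c$ by Remark~\ref{rem:slope}, and its first and last segments are an $ac$-seam and a $bc$-seam of $p_1$. So $p_1$ is full.

Suppose that $C$ has no $ab$-seam in $p_1$. As in the proof of Lemma~\ref{lem:minimal}, each arc of $C$ in $S_\alpha$ joins two different circles, so $p_1$ has no $a$-wave or $b$-wave. Hence $c$ is dominant in $p_1$. By Lemma~\ref{lem:dominant} and induction, on any path in $\T_V$ which continues beyond $p_1$, the new meridian of each triple is dominant. None of these triples is full.

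Therefore all the triples on the path between two full triples are full, and $\F_V(C)$ is connected. By Lemma~\ref{lem:arcs}(3), $h$ is locally injective on it. A locally injective graph map between trees is injective.
\end{proof}

\begin{corollary}\label{cor:finite}
Only finitely many mapping classes extend over $V$, preserve $C$, and act trivially on $H_1(V)$.
\end{corollary}

\begin{proof}
Such a class preserves $\F_V(C)$ and acts trivially on $L_V=H^1(V)$. By Proposition~\ref{pro:tree} it fixes every full triple $p$. The union $p\cup C$ cuts $\Sigma$ into disks, so only finitely many classes preserve both $p$ and $C$.
\end{proof}

\begin{corollary}\label{cor:growth}
Fix a norm on $L_V\otimes\R$. There is a constant $K$ such that $n_d\le K\|[d]\|$ for every meridian $d$ of every triple which is full for $C$.
\end{corollary}

\begin{proof}
Fix a full triple $p_0$, and consider a path in $\F_V(C)$ which leaves $p_0$ through $\{a,b\}$. Orient $a$ and $b$ so that the first new meridian has class $[a]+[b]$. As $h$ is injective, each later meridian can be oriented so that its class is the sum of the classes in the preceding pair. Its intersection number with $C$ is at most the sum of theirs, since a full triple has no waves. By induction, $[d]=s[a]+t[b]$ with $s,t\ge0$ and $n_d\le sn_a+tn_b$.
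\end{proof}

\section{Monotone words}\label{sec:words}

Let $T=(\R^2\ssm\Z^2)/\Z^2$ be the once-punctured torus. A primitive class $u\in H^1(T)$ is a linear functional on $\R^2$, and the lines on which $u$ is an integer project to a cooriented arc $\ell_u\subset T$.

A closed curve in $T$ is {\it reduced} with respect to $\ell_u$ if no subarc between two consecutive crossings is homotopic into $\ell_u$ relative to its ends. Such a curve crosses $\ell_u$ the least number of times in its free homotopy class, namely the translation length in the dual tree.

\begin{definition}
A conjugacy class $w$ in $\pi_1(T)$ is {\it $u$-monotone} if it is represented by a curve all of whose crossings with $\ell_u$ are positive. Equivalently, the least number of crossings is $u(w)$.
\end{definition}

\begin{remark}\label{rem:positive}
If $u_1,u_2$ is a basis of $H^1(T)$, then $\ell_{u_1}$ and $\ell_{u_2}$ cut $T$ into a disk and are dual to a basis of $\pi_1(T)$. By Nielsen's theorem $\mathrm{Out}(F_2)\cong GL_2(\Z)$, every basis arises in this way up to conjugation. A class $w$ is a positive word in this basis if and only if it is monotone for both $u_1$ and $u_2$. Its length is then $u_1(w)+u_2(w)$.
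\end{remark}

\begin{lemma}\label{lem:convex}
Suppose that $w$ is monotone for linearly independent classes $u$ and $u'$. Then $w$ is monotone for every primitive class $su+tu'$ with $s,t$ positive rationals.
\end{lemma}

\begin{proof}
Choose a generic curve $\gamma$ representing $w$ which has the fewest crossings with $\ell_u\cup\ell_{u'}$. Suppose that $\gamma$ is not reduced with respect to $\ell_u$. Extend the offending subarc slightly at both ends, and replace it by a homotopic straight segment parallel to $\ell_u$. This removes two crossings with $\ell_u$. It adds none with $\ell_{u'}$, since a segment in $\R^2$ crosses only the lines which separate its ends. This contradiction shows that $\gamma$ is reduced with respect to $\ell_u$, and likewise $\ell_{u'}$. Hence all its crossings are positive.

The lines for $u$ and $u'$ divide $\R^2$ into parallelograms, and every point of $\Z^2$ is a vertex of this grid. So $\gamma$ is homotopic in $T$ to the polygonal curve through the centers of the parallelograms which it visits. Each side of this polygon increases one of $u,u'$ and preserves the other. Thus $su+tu'$ is strictly increasing along it.
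\end{proof}

\chap{The axes of pseudo-Anosov elements}\label{cpt:axes}

From now on $M=V\cup_\Sigma W$ is an irreducible genus two splitting with Goeritz group $\G\subset\Mod(\Sigma)$. In genus two, a splitting with disjoint essential disks on opposite sides is reducible, see for example \cite{Th}. So every meridian of $W$ is disk-busting in $V$, and every meridian of $V$ is disk-busting in $W$. The results of Section~\ref{sec:full} therefore apply on both sides.

We write $a,b,c$ for meridians of $V$, and $\alpha$ and $p$ for its pairs and triples. For $W$ we use $x,y,z$, $\beta$ and $q$.

\section{Fullness along an axis}\label{sec:axis}

The following lemma is the point at which the two handlebodies interact.

\begin{lemma}\label{lem:inherit}
Let $p$ be a triple of $V$ and let $q=\{x,y,z\}$ be a triple of $W$. Suppose that $p$ is full for $x\cup y$, and that $z$ is dominant in $q$ for the multicurve $p$. Then $p$ is full for $z$.
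\end{lemma}

\begin{proof}
It suffices to show that every type of seam which occurs in $x$ also occurs in $z$, as the same argument applies to $y$.

Let $Q$ be one of the two pairs of pants of $q$. Every arc of $p\cap Q$ which starts on $x$ ends on $z$. These arcs cut $Q$ into regions, one for each component of $x\ssm p$. One region is adjacent to $y$. The others are rectangles, and their interiors miss $p$. Thus every component of $x\ssm p$, with one exception, is parallel to a component of $z\ssm p$ of the same type.

Let $s\subset x$ be a seam of $p$. Then $\iota(s)\subset x$ is a seam of the same type, and it differs from $s$ because it lies in the other pair of pants of $p$. At most one of $s$ and $\iota(s)$ is the exception.
\end{proof}

We need two standard facts about a pseudo-Anosov class $f$ of a closed orientable surface, with dilatation $\lambda$.

\begin{theorem}\label{thm:pA}\hfill
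\begin{enumerate}
\item For any two essential curves $a$ and $x$, the sequence $\lambda^{-n}\,i(f^n(a),x)$ has a positive limit, where $i$ is the geometric intersection number \cite[Expos\'e 12]{FLP}.
\item Counted with multiplicity, at most one eigenvalue of $f$ on first homology has modulus at least $\lambda$.
\end{enumerate}
\end{theorem}

For (2), recall that the homological spectral radius is less than $\lambda$ unless the invariant foliations are orientable \cite{BB}. If they are orientable, then $\pm\lambda$ is a simple eigenvalue and all the others have smaller modulus \cite[Theorem 5.3]{McM}.

Let $f\in\G$ be pseudo-Anosov. It fixes no vertex of $\T_W$, so it translates along an axis
$$\dots,\ \beta_{-1},\ q_{-1},\ \beta_0,\ q_0,\ \beta_1,\ q_1,\ \dots$$
in which $q_i=\beta_i\cup\beta_{i+1}$. We keep this notation for the rest of the chapter.

\begin{lemma}\label{lem:escape}
No triple of $V$ is full for all the pairs on a ray of the axis.
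\end{lemma}

\begin{proof}
Suppose that $p$ is such a triple. After replacing $f$ by $f^{-1}$ if necessary, there is a pair $\beta$ such that $p$ is full for $f^{-n}(\beta)$ for all $n\ge0$. Then $f^n(p)$ is full for $\beta$. For $a\in p$, Corollary~\ref{cor:growth} gives
$$i(f^n(a),\beta)\le K\,\|f_*^n[a]\|.$$
By Theorem~\ref{thm:pA}(1), the restriction of $f_*$ to $L_V$ has an eigenvalue of modulus at least $\lambda$.

This restriction is a $2\times2$ matrix of determinant $\pm1$, so it has the same spectral radius as its inverse. The action of $f_*$ on $H_1(\Sigma)/L_V$ is dual to that inverse. We obtain a second eigenvalue of modulus at least $\lambda$, contradicting Theorem~\ref{thm:pA}(2).
\end{proof}

\begin{proposition}\label{pro:mutual}
If a triple $p$ of $V$ is full for $\beta_i$, then $q_{i-1}$ and $q_i$ are both full for $p$. In particular $h(q_{i-1})\ne h(q_i)$ for every $i$.
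\end{proposition}

\begin{proof}
Write $\beta_i=\{x,y\}$ and $q_i=\{x,y,z\}$. All dominance in this proof is for the multicurve $p$.

Suppose that $z$ is dominant in $q_i$. By Lemma~\ref{lem:inherit}, $p$ is full for $z$, and hence for $\beta_{i+1}$. By Lemma~\ref{lem:dominant}, the new meridian of $q_{i+1}$ is dominant. We can repeat this argument, so $p$ is full for every $\beta_j$ with $j\ge i$. This contradicts Lemma~\ref{lem:escape}. For the same reason, the meridian of $q_{i-1}$ which is not in $\beta_i$ is not dominant in $q_{i-1}$.

If $x$ or $y$ were dominant in one of $q_{i-1},q_i$, then by Lemma~\ref{lem:dominant} the third meridian of the other would be dominant. We have just excluded this. So both triples are full for $p$.

A triple $p$ which is full for $\beta_i$ exists by Lemma~\ref{lem:minimal}. The last assertion then follows from Proposition~\ref{pro:tree}, applied to $\F_W(p)$.
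\end{proof}

\section{Positivity along an axis}\label{sec:positive}

\begin{definition}
An oriented pair $(x,y)$ of $W$ is {\it positive with respect to} a pair $\alpha$ of $V$ if $\alpha$ can be oriented so that all the points of $\alpha\cap(x\cup y)$ have positive sign. We call $(x,y)$ {\it positive} if there is such an $\alpha$.
\end{definition}

In that case $x$ and $y$ are positive words in the basis dual to $\alpha$. Each of them contains both letters, since each is disk-busting.

\begin{proposition}\label{pro:positive}
Every pair on the axis is positive for every choice of orientations of its two meridians.
\end{proposition}

\begin{proof}
Say that $\beta_i=\{x,y\}$ is {\it forward positive} if it is positive when oriented so that the third meridian of $q_i$ has class $\pm([x]+[y])$.

\begin{claim}\label{cl:start}
Some pair on the axis is forward positive.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:start}]
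Let $p=\{a,b,c\}$ be full for $\beta_0$. By Lemma~\ref{lem:escape}, there is an index $j$ such that $p$ is full for $\beta_{j-1}$ but not for $\beta_j=\{x,y\}$. As $p$ is full for the multicurve $q_{j-1}$, which contains $\beta_j$, the curves $x$ and $y$ have no waves in $p$. Some meridian, say $c$, is dominant for $\beta_j$. Hence each of $x$ and $y$ crosses $c$ and $a\cup b$ alternately.

Let $P$ and $P'$ be the pairs of pants of $p$. We can orient $x$ and $y$ so that they always cross $c$ from $P$ to $P'$, and always cross $a\cup b$ from $P'$ to $P$. Then $(x,y)$ is positive with respect to $\{a,b\}$. Moreover each of $a,b,c$ crosses $x\cup y$ with a constant sign. So every arc of $p$ in $S_{\beta_j}$ joins circles of opposite signs.

By Proposition~\ref{pro:mutual}, applied to $\beta_{j-1}$, one of these arcs is an $xy$-seam of $q_{j-1}$. By Remark~\ref{rem:slope}, the third meridian of $q_{j-1}$ has class $\pm([x]-[y])$. Since $h(q_j)\ne h(q_{j-1})$, the third meridian of $q_j$ has class $\pm([x]+[y])$.
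\end{proof}

\begin{claim}\label{cl:step}
If $\beta_i$ is forward positive, then so is $\beta_{i+1}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:step}]
Write $\beta_i=\{x,y\}$ and $q_i=\{x,y,z\}$, oriented so that $[z]=[x]+[y]$. Among the pairs of $V$ with respect to which $(x,y)$ is positive, let $\alpha=\{a,b\}$ meet $\beta_i$ in the fewest points. By Lemma~\ref{lem:arcs}(1), there is a triple $p=\{a,b,c\}$ in which $\beta_i$ has an $ab$-seam.

We first check that $p$ is full for $\beta_i$. If not, we may assume that $a$ is dominant. Positivity excludes $a$-waves, so $x$ and $y$ cross $a$ and $b\cup c$ alternately. They always cross $a$ into the same pair of pants, and so they always leave it through $b\cup c$. Thus $(x,y)$ is positive with respect to $\{b,c\}$. But this pair meets $\beta_i$ in only $|a\cap\beta_i|$ points, contradicting the choice of $\alpha$.

By Proposition~\ref{pro:mutual}, some arc $e$ of $p$ is an $xy$-seam of $q_i$. As $[z]=[x]+[y]$, the arc $e$ joins circles of the same sign in $S_{\beta_i}$. Every arc of $\alpha$ joins circles of opposite signs. Hence $e\subset c$, and $e$ is disjoint from $\alpha$.

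The meridian $z$ is the oriented band sum of $x$ and $y$ along $e$, so it too crosses $\alpha$ only positively. Suppose that $\beta_{i+1}=\{x,z\}$, the other case being the same. Then $(x,z)$ is positive. The remaining meridian $y$ of $q_i$ has class $[z]-[x]$. Therefore the third meridian of $q_{i+1}$ has class $\pm([x]+[z])$.
\end{proof}

By the two claims, $\beta_i$ is forward positive for all large $i$. This property is invariant under $f$, so it holds for every $i$. The same argument applies to the axis traversed in the opposite direction. Since $h(q_{i-1})\ne h(q_i)$, the two directions give the two relative orientations of $x$ and $y$.
\end{proof}

For the rest of this chapter and in Section~\ref{sec:pA}, $\bar x$ denotes the class of $x$ in $H_1(V)$. We identify $\pi_1(V)$ with $\pi_1(T)$. By Nielsen's theorem, monotonicity for a class in $H^1(V)$ does not depend on the identification.

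\begin{corollary}\label{cor:monotone}
Let $\{x,y\}$ be a pair on the axis, with any orientations.
\begin{enumerate}
\item The classes $\bar x$ and $\bar y$ are linearly independent. They span a subgroup of $H_1(V)$ of finite index $|H_1(M)|$.
\item Let $\zeta(\bar x,\bar y)\in H^1(V)$ be the primitive class which is positive on $\bar x$ and vanishes on $\bar y$. Then $x$ is $\zeta(\bar x,\bar y)$-monotone.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{pro:positive} and Remark~\ref{rem:positive}, $x$ is monotone for primitive classes $u$ and $u'$ with
$$u(\bar x)>0,\quad u(\bar y)>0,\quad u'(\bar x)>0,\quad u'(\bar y)<0.$$
These signs show that $\bar x,\bar y$ are independent, and that $u,u'$ are independent. As $H_1(M)=H_1(V)/\langle\bar x,\bar y\rangle$, we get (1). The class $\zeta(\bar x,\bar y)$ is a positive multiple of $|u'(\bar y)|\,u+u(\bar y)\,u'$. So (2) follows from Lemma~\ref{lem:convex}.
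\end{proof}

\chap{Proof of the main theorem}\label{cpt:proof}

By a theorem of Ivanov \cite{Iv}, an infinite subgroup of $\Mod(\Sigma)$ either contains a pseudo-Anosov element or preserves a multicurve. The next two sections treat these two possibilities for $\G$.

\section{$\G$ contains a pseudo-Anosov element}\label{sec:pA}

\begin{proposition}\label{pro:pA}
Suppose that $\G$ contains a pseudo-Anosov element, and let $\A\subset\T_W$ be the union of the axes of all such elements. Then $\A$ is a $\G$-invariant subtree on which $h$ is injective. The group $\G$ acts on $\A$ with finite stabilizers and finite quotient.
\end{proposition}

\begin{proof}
The set $\A$ is invariant because conjugates of pseudo-Anosov elements are pseudo-Anosov. Suppose that two such elements $f,g\in\G$ have disjoint axes. Then they have no common nontrivial power, so their fixed points in the Thurston boundary are distinct. It follows that $f^ng^n$ is pseudo-Anosov for large $n$, see \cite{Iv} or \cite[Theorem 1.4]{FM}. In a tree, the product of two translations with disjoint axes has an axis which meets both of them. So $\A$ is connected.

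Let $\beta\in\A$ be a pair, and let $p$ be full for $\beta$. Every edge of $\A$ lies on an axis. So by Proposition~\ref{pro:mutual}, all the neighbors of $\beta$ in $\A$ lie in $\F_W(p)$. By Proposition~\ref{pro:tree}, $h$ is locally injective on $\A$, and hence injective. In particular each pair has exactly two neighbors in $\A$.

A finite index subgroup of the stabilizer of $\beta$ preserves both meridians of $\beta$ with their orientations. By Corollary~\ref{cor:monotone}(1) it acts trivially on $H_1(V)$, and by Corollary~\ref{cor:finite} it is finite. Hence all vertex stabilizers are finite.

It remains to show that the quotient is finite. Call a pair {\it turning} if it occurs as $\beta_i$ on some axis, and the meridian which it shares with $\beta_{i+1}$ differs from the one which it shares with $\beta_{i-1}$.

\begin{claim}\label{cl:turning}
There are only finitely many $\G$-orbits of turning pairs.
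\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:turning}]
Let $\beta_i=\{x,y\}$ be turning, with $\beta_{i+1}=\{x,z\}$ and $\beta_{i-1}=\{y,z'\}$. Choose orientations so that $[z]=[x]+[y]$ and $[z']=[x]-[y]$. Apply Corollary~\ref{cor:monotone}(2) to these three pairs. We find that
\begin{align*}
x&\ \text{ is monotone for }\ \zeta(\bar x,\bar y)\ \text{ and }\ \zeta(\bar x,\bar x+\bar y),\\
y&\ \text{ is monotone for }\ \zeta(\bar y,\bar x)\ \text{ and }\ \zeta(\bar y,\bar x-\bar y).
\end{align*}
The two classes in each line are independent. By Lemma~\ref{lem:convex}, $x$ is monotone for all primitive classes in the open cone spanned by the first two. The same holds for $y$ and the last two.

The integer matrix with columns $\bar x,\bar y$ has determinant $\pm|H_1(M)|$. There are finitely many such matrices up to left multiplication by $GL_2(\Z)$. So we may choose the identification $\pi_1(V)\cong\pi_1(T)$, depending on $\beta_i$, so that $(\bar x,\bar y)$ belongs to a fixed finite list.

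The two cones depend only on the member of the list. Every open cone contains a basis of $H^1(T)$, and we fix one in each. By Remark~\ref{rem:positive}, $x$ is a positive word of a fixed length in a fixed basis, and so is $y$. Thus the conjugacy classes $x$ and $y$ belong to a finite set which depends only on $|H_1(M)|$.

Consequently there is a number $B$, depending only on $|H_1(M)|$, such that $x$ and $y$ have total cyclic length at most $B$ in some basis of $\pi_1(V)$. By Lemma~\ref{lem:minimal}, some pair $\alpha$ of $V$ satisfies $|\alpha\cap\beta_i|\le B$.

Up to the action of $\Mod(\Sigma)$, there are finitely many Heegaard diagrams with at most $B$ intersection points. A mapping class which takes a pair of $V$ to a pair of $V$, and a pair of $W$ to a pair of $W$, extends over both handlebodies. So it belongs to $\G$, and the claim follows.
\end{proof}

Every axis contains a turning pair. Otherwise one meridian would belong to all of its pairs, and it would be periodic under a pseudo-Anosov class. By periodicity, the turning pairs cut each axis into finite segments. All the pairs of such a segment contain a common meridian $x$.

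A segment is determined by its initial turning pair, its first edge, and the meridian $x$. Indeed, each pair has only two neighbors in $\A$, each triple containing $x$ has only two pairs containing $x$, and the segment stops at the first turning pair it reaches. So at most four segments start at any turning pair. By Claim~\ref{cl:turning} there are finitely many orbits of segments, and these segments cover $\A$.
\end{proof}

\section{$\G$ preserves a multicurve}\label{sec:reducible}

We begin with two well known facts, whose proofs are short.

\begin{lemma}\label{lem:unique}
Let $\gamma$ be an essential curve which is not disk-busting in $W$. Then the stabilizer of $\gamma$ in $\G$ preserves a nonempty finite set of meridians of $W$.
\end{lemma}

\begin{proof}
This is clear if $\gamma$ is a meridian. If $\gamma$ bounds a separating disk, take the meridians of the two solid tori on its sides. Suppose that $\gamma$ bounds no disk in $W$. It misses an essential disk, and hence a meridian $x$. We show that $x$ is unique.

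The curve $\gamma$ lies on the solid torus obtained by cutting $W$ along $x$. By Dehn's lemma it is a nonzero power of the core, so its class in $H_1(W)$ is nonzero. Therefore all the meridians which miss $\gamma$ represent the same element of $H^1(W)$ up to sign. In particular, no two distinct ones are disjoint.

Let $x'$ be a second such meridian, and choose disks bounded by $x$ and $x'$ which intersect minimally. Surgery along an outermost subdisk of the second splits the first into two disks, at least one of which is nonseparating. Its boundary misses $\gamma$ and $x$, so it is isotopic to $x$. But it meets $x'$ in fewer points than $x$ does, a contradiction.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\gamma$ be a curve which is disk-busting in $V$ and represents a power of the commutator of a basis of $\pi_1(V)$. Then $(V,\gamma)$ is homeomorphic to $(R\times I,\partial R\times\{1/2\})$, where $R$ is a torus with one boundary component. In particular $\gamma$ is separating.
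\end{lemma}

\begin{proof}
Take $\alpha=\{a,b\}$ as in Lemma~\ref{lem:minimal}. Up to conjugacy and inversion, the commutator does not depend on the basis. So $\gamma$ spells the $k$-th power of the commutator of the dual basis, for some $k\ge1$.

By Lemma~\ref{lem:arcs}(2), $\gamma\cap S_\alpha$ consists of four bands of $k$ parallel arcs, which join $a^+,b^+,a^-,b^-$ in a cycle. The word prescribes how the ends of these bands are matched, and each band is matched with a whole band. The bands therefore form an annulus containing $k$ parallel curves, and $k=1$.

This determines $(\Sigma,\alpha,\gamma)$ up to homeomorphism, and hence determines $(V,\gamma)$. The product $R\times I$ satisfies the hypothesis, so it is the only example.
\end{proof}

\begin{proposition}\label{pro:reducible}
Suppose that $\G$ preserves a multicurve. Then the action of $\G$ on $H_1(\Sigma)$ has finite kernel, and (1) or (2) of Theorem~\ref{thm:main} holds.
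\end{proposition}

\begin{proof}
Call a curve {\it stable} if its $\G$-orbit is finite. By hypothesis there is a stable curve. If it is not disk-busting in $W$, then Lemma~\ref{lem:unique} gives a stable meridian of $W$, which is disk-busting in $V$. So after exchanging $V$ and $W$ if necessary, we have a stable curve $\gamma$ which is disk-busting in $V$.

The stabilizer $\G_\gamma$ has finite index in $\G$. By Corollary~\ref{cor:finite}, the homomorphism
$$\G_\gamma\longrightarrow\mathrm{Out}(\pi_1(V))\cong GL_2(\Z)$$
has finite kernel. This proves the first assertion.

Assume that (1) fails. Then the image of $\G_\gamma$ is not virtually cyclic, so it contains a matrix in $SL_2(\Z)$ with trace greater than two. The corresponding pseudo-Anosov map of $T$ has no nontrivial periodic conjugacy classes other than the peripheral ones. Hence $\gamma$ is a power of the commutator. By Lemma~\ref{lem:product}, $\gamma$ is separating and $(V,\gamma)$ is a product.

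This argument applies to every stable curve which is disk-busting in $V$ or in $W$. In particular no meridian of $W$ is stable, since meridians are nonseparating. By Lemma~\ref{lem:unique}, $\gamma$ is disk-busting in $W$, and so $(W,\gamma)$ is a product as well.

Write $\Sigma=R\cup_\gamma R'$. The two product structures give homeomorphisms $r_V,r_W\colon R\to R'$ which are the identity on $\gamma$. The splitting is induced by the open book with page $R$ and monodromy $\varphi=r_W^{-1}r_V$.

Let $g\in\G_\gamma$ preserve $R$. As $g$ extends over both handlebodies, both $(r_V)_*$ and $(r_W)_*$ intertwine its actions on $H_1(R)$ and $H_1(R')$. So its action on $H_1(R)\cong H_1(V)$ commutes with $\varphi_*$. The centralizer of any element of $SL_2(\Z)$ other than $\pm I$ is virtually cyclic. Hence $\varphi_*=\pm I$.

The preimage of $\{\pm I\}$ in $\Mod(R,\partial R)\cong B_3$ is the center, so $\varphi$ is central. For any $\psi\in\Mod(R,\partial R)$ we then have
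$$\psi\cup r_V\psi r_V^{-1}=\psi\cup r_W\psi r_W^{-1}\quad\text{in }\Mod(\Sigma).$$
The left side extends over $V$ and the right side extends over $W$. Therefore the subgroup of $\G_\gamma$ which preserves $R$ maps onto $SL_2(\Z)$, and (2) holds.
\end{proof}

\section{The proof}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\G$ is finite, then (1) holds. If $\G$ preserves a multicurve, then (1) or (2) holds by Proposition~\ref{pro:reducible}. Otherwise $\G$ contains a pseudo-Anosov element, and (3) holds by Proposition~\ref{pro:pA} and Corollary~\ref{cor:monotone}(1).

A group which acts on a tree with finite stabilizers and finite quotient is finitely generated and virtually free \cite{Ser}. This applies to $\G$ in case (3). In case (2) it applies to a finite index subgroup, which acts on the Farey tree. In case (1) the conclusion is immediate.

Finally, let $N$ be the kernel of the action of $\G$ on $H_1(\Sigma)$. If $\G$ preserves a multicurve, then $N$ is finite by Proposition~\ref{pro:reducible}. If $\G$ contains a pseudo-Anosov element, then $N$ fixes $\A$ pointwise, because $h$ is injective on $\A$. So $N$ is finite in all cases. The Torelli group is torsion-free, and hence $N$ is trivial.
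\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Finitely generated virtually free groups are finitely presented, so Theorem~\ref{thm:main} covers the irreducible splittings. The reducible ones are covered by the theorem of Cho and Koda \cite{CK} quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bridge}]
A $3$-bridge sphere lifts to a genus two Heegaard surface of the double branched cover. By \cite[Section 2]{HIKK}, the Goeritz group of the bridge decomposition is the quotient of the hyperelliptic Goeritz group of this splitting by the covering involution. In genus two the hyperelliptic Goeritz group is the whole Goeritz group. The result follows from Corollary~\ref{cor:all}.
\end{proof}

\end{document}
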